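\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\M}{\mathcal M}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}

\title[Gaussian Area and Arithmetic B\'ezout]{Gaussian Area of Complex Cones and the Sharp Arithmetic B\'ezout Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the projective height of a proper intersection of effective cycles in $\PP^N$, over the integers of a number field, satisfies $h(X.Y)\leq \deg(Y)h(X)+\deg(X)h(Y)$ with no error term. This was conjectured by Bost, Gillet and Soul\'e in 1994. We determine all cases of equality and also obtain a bound for improper intersections. The proof treats the cone over a projective variety as a self-shrinker of mean curvature flow. It uses a \emph{Gaussian Chow norm} and a monotonicity formula for this norm on a family of \emph{correlated joins}.
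\end{abstract}
\maketitle

\section{Introduction}
In \cite{Faltings}, Faltings attached to each subvariety of projective space over a number field a real number, its \emph{height}, which is an arithmetic counterpart of the degree. Philippon \cite{PhilipponI} reached an equivalent notion through Chow forms, and Bost-Gillet-Soul\'e \cite{BGS} developed the theory systematically. One of its central results is an arithmetic version of B\'ezout's theorem, a basic tool in Diophantine approximation. We find the optimal form of this theorem by using ideas from the study of mean curvature flow.

Let $K$ be a number field with ring of integers $\OK$, and put $n=N+1$. An \emph{$m$-cycle} on $\PP^N_{\OK}$ is a cycle of absolute dimension $m$, so its generic fiber has dimension $m-1$. We write $\deg Z$ for the degree of the generic fiber and $Z_\sigma$ for the complex cycle given by an embedding $\sigma:K\to\C$. The Faltings height $h_F$ is additive, and its value at a closed point is the logarithm of the order of the residue field. If $Z$ is integral of dimension $m\geq 1$ and $\ell$ is a linear form over $\OK$ that does not vanish identically on $Z$, then
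\begin{equation}\label{InductionEqn}
h_F(Z\cdot \ell)=h_F(Z)+\sum_{\sigma}\int_{Z_\sigma}\log\frac{|\ell^\sigma(z)|}{|z|}\,\omega^{m-1}.
\end{equation}
Here $Z\cdot\ell$ is the divisor of $\ell$ on $Z$, and $\omega$ is the Fubini-Study form for which a line has area one; see \cite[Section 3.2]{BGS}. The \emph{projective height} of an $m$-cycle is
$$
h(Z)=h_F(Z)-[K:\Q]\,s_m\deg Z,\qquad s_m=\frac12\sum_{k=1}^{m-1}\sum_{j=1}^k\frac1j.
$$
It vanishes on coordinate subspaces and is non-negative on effective cycles \cite[Section 5.2]{BGS}.

Let $X$ be an effective $p$-cycle and $Y$ an effective $q$-cycle, where $p,q\geq1$ and $p+q\geq n$. Suppose their generic fibers meet properly. The product $X.Y$ is then a $(p+q-n)$-cycle. It is defined up to rational equivalence inside closed fibers, and this ambiguity does not affect its height. The arithmetic B\'ezout theorem of \cite[Section 5.5]{BGS} states that
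\begin{equation}\label{BGSEqn}
h(X.Y)\leq \deg(Y)h(X)+\deg(X)h(Y)+c\,[K:\Q]\deg(X)\deg(Y)
\end{equation}
with
$$
c=\frac{2n-p-q}{2}\log 2.
$$
A similar estimate is proved in \cite{PhilipponIII}. This constant grows linearly with the codimensions of $X$ and $Y$. Bost-Gillet-Soul\'e expected it to be unnecessary; see the introduction and Section 5.5 of \cite{BGS}.

\begin{conj}\label{BGSConj}
Inequality \eqref{BGSEqn} holds with $c=0$.
\end{conj}

For two linear subspaces this is an inequality of Schmidt \cite{Schmidt} and Struppeck-Vaaler \cite{SV}. Further special cases, such as that of one linear cycle, are contained in \cite{BGS}. To our knowledge the general case has remained open. We prove it.

\begin{thm}\label{MainThm}
Let $X$ be a $p$-cycle and $Y$ a $q$-cycle on $\PP^N_{\OK}$, with $p,q\geq 1$ and $p+q\geq n$. If their generic fibers are effective and meet properly, then
$$
h(X.Y)\leq \deg(Y)h(X)+\deg(X)h(Y).
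$$
When both degrees are positive, equality holds if and only if for every $\sigma$ there is an orthogonal splitting $\C^n=A\oplus A^\perp$ in which the affine cones over $X_\sigma$ and $Y_\sigma$ have the form $X_0\times A^\perp$ and $A\times Y_0$.
\end{thm}

Thus equality occurs exactly when the two cycles depend on mutually orthogonal sets of variables. In particular, the constant $c=0$ cannot be lowered for any $N$, $p$ and $q$. With no error term, the inequality can be iterated without loss.

\begin{cor}\label{ManyCor}
Let $X_1,\ldots,X_k$ be effective cycles of positive degree and positive codimension on $\PP^N_{\OK}$. If their codimensions sum to at most $n$ and their generic fibers meet properly, then
$$
\frac{h(X_1.\cdots .X_k)}{\deg X_1\cdots\deg X_k}\leq \sum_{i=1}^k\frac{h(X_i)}{\deg X_i}.
$$
\end{cor}

The method also applies when the intersection is not proper. We do not remove the error term in this case, but we obtain $\log\frac54$ where \eqref{BGSEqn} has $\log 2$. The height of a variety over $K$ means that of its Zariski closure.

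\begin{thm}\label{ImproperThm}
Let $X,Y\subset\PP^N_K$ be irreducible varieties of dimensions $p-1$ and $q-1$. The irreducible components $C$ of $X\cap Y$ satisfy
$$
\sum_C h(C)\leq \deg(Y)h(X)+\deg(X)h(Y)+c'\,[K:\Q]\deg(X)\deg(Y),
$$
where $c'=\frac12\min\{p+q,\,2n-p-q\}\log\frac54$.
\end{thm}

Our use of Gaussian weights is suggested by Bernstein's comparison \cite{Bernstein} of the Li-Yau conformal volume of a self-shrinker with its Colding-Minicozzi entropy. He relates integrals against the conformal weights $(1+|\mathbf x|^2)^{-m}$ to Gaussian integrals by adding Euclidean directions. He then moves the weight by the heat flow. A pointwise matrix inequality makes the weighted area monotone, as in the formulas of Huisken \cite{Huisken} and Hamilton \cite{Hamilton}, and on a self-shrinker the long-time limit of the weight gives the sharp bound.

There is a partial analogy for heights. The Fubini-Study volume is given by such a conformal weight. Adding one complex direction turns it into the Gaussian area of the affine cone, and that cone is a self-shrinker. We put the Ornstein-Uhlenbeck heat kernel on the product of two cones. At short times it detects their intersection, and at infinite time it is a product Gaussian. No theorem of \cite{Bernstein} is used directly, and the monotone quantity we need is different. We describe it next.

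\subsection{Gaussian Chow norm}
Let $V$ be a complex vector space. By a \emph{cone} of dimension $m\geq1$ and degree $d$ we mean the affine cone $Z\subset V$ over an effective cycle $\PP Z$ of pure dimension $m-1$ and degree $d$. Integrals over $Z$ count multiplicities. For a Hermitian form $\varphi$ on $V$ we write $\varphi(z)$ for $\varphi(z,z)$. When $\varphi$ is positive definite, the \emph{Gaussian area measure} of $Z$ is
$$
d\gamma_\varphi=\pi^{-m}e^{-\varphi(z)}\,d\mathcal H^{2m}_\varphi\qquad\text{on } Z,
$$
where the Hausdorff measure is computed in the metric $\varphi$. Up to a rescaling, this is the measure used in \cite{CM} to define entropy. Its total mass is $d$.

A \emph{$\varphi$-Gaussian form} is a centered, circularly symmetric Gaussian vector $\xi\in V^*$ with $\E|\xi(z)|^2=\varphi(z)$ for all $z$. Let $R$ be a Chow form of $Z$, which is a polynomial on $(V^*)^m$. We define its \emph{Gaussian Chow norm} by
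$$
\log\|R\|_\varphi=\E\log|R(\xi_1,\ldots,\xi_m)|-d\,\kappa_m,\qquad \kappa_m=\E\log|\det G_m|.
$$
Here the $\xi_i$ are independent $\varphi$-Gaussian forms and $G_m$ is an $m\times m$ matrix of independent standard complex Gaussians. When $m=0$, a Chow form is a non-zero number, $\kappa_0=0$ and $\|R\|_\varphi=|R|$. This is a renormalization of Philippon's Mahler measure on a product of spheres \cite{PhilipponI}.

If $Z$ is a linear subspace with basis $e_j$ and $R=\det(\xi_i(e_j))$, then $\|R\|_\varphi^2$ is the Gram determinant of that basis. For a general cone, the norm varies as an average of the Gram determinants of the tangent spaces.

\begin{thm}\label{VariationThm}
If $s\mapsto\varphi_s$ is a smooth path of positive definite Hermitian forms, then
$$
\frac{d}{ds}\log\|R\|_{\varphi_s}=\frac12\int_Z\dot\varphi_s(z)\,d\gamma_{\varphi_s}
=\frac12\int_Z\frac{\partial}{\partial s}\log\det\left(\varphi_s|_{T_zZ}\right)d\gamma_{\varphi_s}.
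$$
The determinant may be computed in any basis of $T_zZ$ that is independent of $s$.
\end{thm}

The first equality is the known formula for the derivative of the Chow norm; see Zhang \cite{Zhang} and Phong-Sturm \cite{PS}. The second is a first variation identity for self-shrinkers. Together they transfer to Chow forms any determinant inequality that can be proved by differentiating along a path. In this respect the argument also resembles the heat flow proofs of Brascamp-Lieb inequalities in \cite{CLL,BCCT}.

\subsection{Correlated joins}
Let $X,Y\subset\C^n$ be cones of dimensions $p$ and $q$. Their \emph{join} is the cone $W=X\times Y\subset\C^n\oplus\C^n$. It has dimension $m=p+q$ and degree $d=\deg X\deg Y$. Set
$$
r=\max\{p+q-n,0\}.
$$
For $0\leq\rho<1$ we give the join the metric
\begin{equation}\label{MehlerEqn}
\varphi_\rho(x,y)=|x|^2+|y|^2-2\rho\operatorname{Re}\langle x,y\rangle
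=\frac{1+\rho}{2}|x-y|^2+\frac{1-\rho}{2}|x+y|^2,
\end{equation}
and call the result a \emph{correlated join}. After a dilation, $e^{-\varphi_\rho}$ is the joint density of the Ornstein-Uhlenbeck process at two times a distance $-\log\rho$ apart. For a Chow form $R$ of $W$, put
$$
\M(\rho)=\log\|R\|_{\varphi_\rho}-\frac{rd}{2}\log(1-\rho^2).
$$

Write $u=(u_0,\ldots,u_N)$ for the linear forms $u_j=x_j-y_j$, which define the diagonal. When $p+q\geq n$, define a polynomial in $r$ linear forms on $\C^n$ by
$$
R^\Delta(\eta_1,\ldots,\eta_r)=R\big(u_0,\ldots,u_N,\eta_1(x),\ldots,\eta_r(x)\big).
$$
If $X$ and $Y$ meet properly, that is, if $\dim X\cap Y=r$, then $R^\Delta$ is a Chow form of $X.Y$. We denote its norm for the standard metric of $\C^n$ by $\|R^\Delta\|$.

\begin{thm}\label{MonotoneThm}
The function $\M$ is non-increasing on $[0,1)$. If $p+q\geq n$ and $X$ and $Y$ meet properly, then
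$$
\log\|R^\Delta\|=\lim_{\rho\to1}\M(\rho)\leq\M(0)=\log\|R\|_{\varphi_0}.
$$
Equality holds if and only if $X=X_0\times A^\perp$ and $Y=A\times Y_0$ for some subspace $A\subset\C^n$ and cones $X_0\subset A$, $Y_0\subset A^\perp$, where a multiple of the origin is allowed as a cone.
\end{thm}

The proof of \eqref{BGSEqn} in \cite{BGS} also intersects the join with the diagonal. It uses an estimate valid for every cycle in $\PP^{2N+1}$, and the height of the diagonal accounts for the $\log 2$. Theorem \ref{MonotoneThm} uses the additional fact that each tangent space of $W$ is a product. Theorem \ref{MainThm} follows from it and the standard properties of joins.

\section{Properties of Gaussian areas of complex cones}
Throughout this section and the next, $Z\subset V$ is a cone of dimension $m\geq 1$ and degree $d$. We write $\omega_\varphi$ for the Fubini-Study form of $\varphi$. If $\xi_2,\ldots,\xi_m$ are independent $\varphi$-Gaussian forms, then almost surely they cut $Z$ properly in $d$ lines, counted with multiplicity. Let $z_1,\ldots,z_d$ span these lines.

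Our first lemma converts Fubini-Study integrals into Gaussian ones.

\begin{lem}\label{PolarLem}
If $F$ is a Borel function on $\PP(V)$ that is bounded from above, then
$$
\E\sum_{j=1}^dF([z_j])=\int_{\PP Z}F\,\omega_\varphi^{m-1}=\int_ZF([z])\,d\gamma_\varphi=\frac1m\int_ZF([z])\varphi(z)\,d\gamma_\varphi .
$$
\end{lem}
\begin{proof}
The kernel of $\xi_2,\ldots,\xi_m$ is a subspace of codimension $m-1$ whose law is invariant under the unitary group of $\varphi$. So the first equality is Crofton's formula.

The unit sphere of $Z$ fibers over $\PP Z$ by a Riemannian submersion whose fibers have length $2\pi$. The volume form of the base is $\pi^{m-1}\omega_\varphi^{m-1}/(m-1)!$. In polar coordinates it follows that $z\mapsto([z],\varphi(z))$ pushes $\gamma_\varphi$ forward to the product measure
$$
\omega_\varphi^{m-1}|_{\PP Z}\otimes\frac{t^{m-1}e^{-t}}{(m-1)!}\,dt .
$$
The second factor is a probability measure with mean $m$. This gives the other two equalities.
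\end{proof}

A complex cone is minimal and its position vector is tangent to it, so it is a self-shrinker. We use this through the following identity.

\begin{lem}\label{ShrinkerLem}
For every Hermitian form $b$ on $V$,
$$
\int_Zb(z)\,d\gamma_\varphi=\int_Z\tr_\varphi\left(b|_{T_zZ}\right)d\gamma_\varphi ,
$$
where $\tr_\varphi$ is the complex trace with respect to $\varphi|_{T_zZ}$.
\end{lem}
\begin{proof}
Write $b(z)=\varphi(Bz,z)$ with $B$ self-adjoint for $\varphi$, and consider the vector field $\mathbf v(z)=e^{-\varphi(z)}Bz$. At a regular point of $Z$ we have $z\in T_zZ$. Hence the tangential gradient of $\varphi$ is $2z$, and
$$
\operatorname{div}_Z\mathbf v=2e^{-\varphi(z)}\left(\tr_\varphi\left(b|_{T_zZ}\right)-b(z)\right).
$$
A complex analytic cycle is area minimizing, and therefore stationary, for every constant Hermitian metric \cite[5.4.19]{Federer}. So the tangential divergence of a compactly supported vector field integrates to zero on $Z$. The same holds for $\mathbf v$ by a cutoff argument, because $Z$ has polynomial volume growth and $\mathbf v$ and its derivative have Gaussian decay.
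\end{proof}

\section{Properties of the Gaussian Chow norm}
A Chow form $R$ of $Z$ is a non-zero polynomial in $\xi_1,\ldots,\xi_m\in V^*$, determined up to a scalar. We need two classical properties; see \cite[Chapters 3 and 4]{GKZ} and \cite[Section 4.3]{BGS}.
\begin{enumerate}
\item[(C1)] If $g\in GL_m(\C)$ acts on the tuple $\xi=(\xi_1,\ldots,\xi_m)$ by linear combinations, then $R(g\xi)=(\det g)^dR(\xi)$.
\item[(C2)] If $\ell\in V^*$ vanishes on no component of $Z$, then $R(\ell,\cdot)$ is a Chow form of $Z\cdot\ell$. When $m=1$ and $Z$ consists of the lines $\C z_j$, the form $R(\xi)$ is a multiple of $\prod_j\xi(z_j)$.
\end{enumerate}
By (C1), $|R|$ is symmetric in its arguments. Repeated use of (C2) shows that, in the notation of Lemma \ref{PolarLem}, almost surely
\begin{equation}\label{FactorEqn}
R(\,\cdot\,,\xi_2,\ldots,\xi_m)=c_0\prod_{j=1}^d\langle\,\cdot\,,z_j\rangle\quad\text{for some }c_0\neq0 ,
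\end{equation}
where $\langle\xi,z\rangle=\xi(z)$. The logarithm of the modulus of a non-zero polynomial is integrable for every non-degenerate Gaussian measure, so $\log\|R\|_\varphi$ is finite.

We record the values of the normalizing constants.

\begin{lem}\label{KappaLem}
For $m\geq1$ one has $\kappa_m-\kappa_{m-1}-\kappa_1=s_m-s_{m-1}$. If $\mathbf a$ is an $m\times n$ standard complex Gaussian matrix with $m\geq n$, then
$$
\tfrac12\,\E\log\det(\mathbf a^*\mathbf a)=\kappa_m-\kappa_{m-n}.
$$
\end{lem}
\begin{proof}
Apply the Gram-Schmidt process to the columns of $\mathbf a$. It shows that $\det(\mathbf a^*\mathbf a)$ is a product of independent Gamma variables with shapes $m,m-1,\ldots,m-n+1$. The logarithm of a Gamma variable of shape $j$ has mean $\psi(j)$, where $\psi$ is the digamma function. Taking $n=m$ gives $\kappa_m=\frac12\sum_{j=1}^m\psi(j)$, and the second claim follows. The first holds because $\psi(m)-\psi(1)=\sum_{j=1}^{m-1}\frac1j$.
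\end{proof}

The next lemma shows that a hyperplane section changes the norm by the archimedean term in the inductive definition of $h$.

\begin{lem}\label{CutLem}
If $\ell\in V^*$ vanishes on no component of $Z$, then
$$
\log\frac{\|R(\ell,\cdot)\|_\varphi}{\|R\|_\varphi}=\int_{\PP Z}\log\frac{|\ell(z)|}{\varphi(z)^{1/2}}\,\omega_\varphi^{m-1}+(s_m-s_{m-1})\,d .
$$
\end{lem}
\begin{proof}
For a $\varphi$-Gaussian form $\xi_1$ and $z\neq0$,
\begin{equation}\label{OneFormEqn}
\E\log|\xi_1(z)|=\tfrac12\log\varphi(z)+\kappa_1 .
\end{equation}
Condition on $\xi_2,\ldots,\xi_m$ and use \eqref{FactorEqn}. This gives
$$
\E\log|R(\ell,\xi_2,\ldots,\xi_m)|-\E\log|R(\xi_1,\ldots,\xi_m)|=\E\sum_{j=1}^d\log\frac{|\ell(z_j)|}{\varphi(z_j)^{1/2}}-d\kappa_1 .
$$
Now apply Lemmas \ref{PolarLem} and \ref{KappaLem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{VariationThm}]
Let $\Phi(t_1,\ldots,t_m)=\E\log|R(\xi_1,\ldots,\xi_m)|$, where the $\xi_i$ are independent and $\xi_i$ is $\varphi_{t_i}$-Gaussian. This function is symmetric. It is also smooth, since derivatives fall on the Gaussian densities, and these derivatives are locally dominated by a wider Gaussian. By \eqref{FactorEqn}, \eqref{OneFormEqn} and Lemma \ref{PolarLem},
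$$
\Phi(t,s,\ldots,s)-\Phi(s,s,\ldots,s)=\frac12\,\E\sum_{j=1}^d\log\frac{\varphi_t(z_j)}{\varphi_s(z_j)}=\frac12\int_Z\log\frac{\varphi_t}{\varphi_s}\,d\gamma_{\varphi_s}.
$$
The integrand is a smooth function of $t$ and $[z]\in\PP(V)$, so we may differentiate at $t=s$. By symmetry and the last equality of Lemma \ref{PolarLem},
$$
\frac{d}{ds}\log\|R\|_{\varphi_s}=m\,\partial_1\Phi(s,\ldots,s)=\frac m2\int_Z\frac{\dot\varphi_s}{\varphi_s}\,d\gamma_{\varphi_s}=\frac12\int_Z\dot\varphi_s\,d\gamma_{\varphi_s}.
$$
This is the first equality. The second follows from Lemma \ref{ShrinkerLem} with $b=\dot\varphi_s$, because $\frac{\partial}{\partial s}\log\det(\varphi_s|_T)=\tr_{\varphi_s}(\dot\varphi_s|_T)$ for every fixed subspace $T$.
\end{proof}

\section{Correlated joins and the diagonal}
We return to the notation of Section 1.2. Given subspaces $S,S'\subset\C^n$ of dimensions $p$ and $q$, let
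$$
1\geq c_1\geq\cdots\geq c_{\min(p,q)}\geq0
$$
be the singular values of the orthogonal projection from $S$ to $S'$. The following elementary computation takes the place of the matrix Harnack inequality in Hamilton's monotonicity formula.

\begin{lem}\label{AngleLem}
One has $c_1=\cdots=c_r=1$ and
$$
\frac12\frac{\partial}{\partial\rho}\log\det\left(\varphi_\rho|_{S\oplus S'}\right)=-\frac{r\rho}{1-\rho^2}-\sum_{i>r}\frac{\rho c_i^2}{1-\rho^2c_i^2}.
$$
If $p+q\geq n$, then $c_i=0$ for all $i>r$ if and only if $S^\perp$ is orthogonal to $S'^\perp$.
\end{lem}
\begin{proof}
The first claim holds because $\dim S\cap S'\geq r$. Choose orthonormal bases $e_i$ of $S$ and $f_j$ of $S'$ with $\langle e_i,f_j\rangle=c_i\delta_{ij}$. In the basis of $S\oplus S'$ formed by the vectors $(e_i,0)$ and $(0,f_j)$, the matrix of $\varphi_\rho$ consists of the blocks
$$
\begin{pmatrix}1&-\rho c_i\\-\rho c_i&1\end{pmatrix}
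$$
and an identity block. Its determinant is $\prod_i(1-\rho^2c_i^2)$, which gives the formula.

Let $P$ and $P'$ be the orthogonal projections onto $S$ and $S'$. If $p+q\geq n$, then
$$
\sum_{i>r}c_i^2=\tr(PP')-(p+q-n)=\tr\big((I-P)(I-P')\big).
$$
The right side is the squared Hilbert-Schmidt norm of $(I-P)(I-P')$. This proves the last claim.
\end{proof}

At a regular point $(x,y)$ of $W$ the tangent space is $T_xX\oplus T_yY$. Let $c_i(x,y)$ be the singular values associated with this pair of subspaces. Theorem \ref{VariationThm} and Lemma \ref{AngleLem}, together with the fact that $\gamma_{\varphi_\rho}$ has mass $d$, give the monotonicity formula.

\begin{prop}\label{MonotoneProp}
For $0\leq\rho<1$,
$$
\M'(\rho)=-\int_W\sum_{i>r}\frac{\rho\,c_i^2}{1-\rho^2c_i^2}\,d\gamma_{\varphi_\rho}\leq0 .
$$
\end{prop}

We next identify the limit as $\rho\to1$. Put
$$
v=x+y,\qquad \alpha=\sqrt{\frac{1+\rho}2},\qquad\beta=\sqrt{\frac{1-\rho}2}.
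$$
Let $\mathbf a$ and $\mathbf b$ be independent $m\times n$ standard complex Gaussian matrices. By \eqref{MehlerEqn}, the $m$ entries of
\begin{equation}\label{FormsEqn}
\xi=\alpha\,\mathbf au+\beta\,\mathbf bv
\end{equation}
are independent $\varphi_\rho$-Gaussian forms.

\begin{prop}\label{LimitProp}
If $p+q\geq n$ and $X$ and $Y$ meet properly, then
$$
\lim_{\rho\to1}\M(\rho)=\log\|R^\Delta\|.
$$
\end{prop}
\begin{proof}
Here $m=n+r$. The cone $W\cap\{u=0\}$ has dimension $r$, and a hyperplane lowers the dimension of a cone by at most one. Hence $u_0,\ldots,u_N$ cut $W$ properly at each successive step. By (C2), $R^\Delta$ is not the zero polynomial.

Almost surely $\mathbf a$ has rank $n$. The Gram-Schmidt process then gives a unitary $m\times m$ matrix $U$, depending measurably on $\mathbf a$ alone, with
$$
U\mathbf a=\begin{pmatrix}\mathbf a'\\0\end{pmatrix},\qquad U\mathbf b=\begin{pmatrix}\mathbf b'\\\mathbf b''\end{pmatrix}.
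$$
The $n\times n$ matrix $\mathbf a'$ is invertible, and $|\det\mathbf a'|^2=\det(\mathbf a^*\mathbf a)$. The blocks $\mathbf b'$ and $\mathbf b''$ have $n$ and $r$ rows. They are standard Gaussian and are independent of each other and of $\mathbf a$. By (C1),
$$
\log|R(\xi)|=d\log\left(\alpha^n\beta^r|\det\mathbf a'|\right)+F(\beta/\alpha),
$$
where
$$
F(\zeta)=\log\left|R\left(u+\zeta\,\mathbf a'^{-1}\mathbf b'v,\ \mathbf b''v\right)\right|,\qquad\zeta\in\C .
$$
In particular $F(\beta/\alpha)$ is integrable. Taking expectations and using Lemma \ref{KappaLem},
\begin{equation}\label{ExpandEqn}
\log\|R\|_{\varphi_\rho}=nd\log\alpha+rd\log\beta+\E F(\beta/\alpha)-d\kappa_r .
\end{equation}

The function $F$ is the logarithm of the modulus of a polynomial in $\zeta$. So its average over the circle $|\zeta|=\varepsilon$ decreases to $F(0)$ as $\varepsilon\downarrow0$. The law of $\mathbf b'$ is invariant under multiplication by $e^{i\theta}$, so this average has the same expectation as $F(\varepsilon)$. By monotone convergence, $\E F(\beta/\alpha)\to\E F(0)$ as $\rho\to1$.

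Since $v=2x-u$, property (C1) gives $R(u,\mathbf b''v)=2^{rd}R(u,\mathbf b''x)$. Hence
$$
\E F(0)-d\kappa_r=rd\log2+\log\|R^\Delta\| .
$$
Finally, $1-\rho^2=(2\alpha\beta)^2$. So \eqref{ExpandEqn} becomes
$$
\M(\rho)=(n-r)d\log\alpha+\log\|R^\Delta\|+o(1),
$$
and $\alpha\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MonotoneThm}]
By Propositions \ref{MonotoneProp} and \ref{LimitProp}, only the case of equality remains. Equality holds if and only if $\M$ is constant. The $c_i$ are continuous on the regular set of $W$, and $\gamma_{\varphi_\rho}$ has positive density there. So by Proposition \ref{MonotoneProp} and Lemma \ref{AngleLem}, $\M$ is constant if and only if
\begin{equation}\label{NormalEqn}
(T_xX)^\perp\ \text{is orthogonal to}\ (T_yY)^\perp\quad\text{for all regular points }x\in X,\ y\in Y .
\end{equation}

If $X=X_0\times A^\perp$ and $Y=A\times Y_0$, then these normal spaces lie in $A$ and $A^\perp$ respectively, so \eqref{NormalEqn} holds. Conversely, assume \eqref{NormalEqn} and let $A$ be the span of the spaces $(T_xX)^\perp$. Every $e\in A^\perp$ is tangent to $X$ at every regular point $x$. Therefore $x+\zeta e$ lies in the component of $X$ through $x$ for small $\zeta\in\C$, and hence for all $\zeta$. Each component of $X$ is thus invariant under translation by $A^\perp$. By \eqref{NormalEqn}, $A\subset T_yY$ at every regular point $y$, and the same argument shows that each component of $Y$ is invariant under translation by $A$.
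\end{proof}

\section{Heights of intersections}
Let $X$ and $Y$ be cycles on $\PP^N_{\OK}$ whose components are flat over $\OK$. Their join $X\#Y$ is the $(p+q)$-cycle on $\PP^{2N+1}_{\OK}$ whose affine cone is the product, over $\OK$, of their affine cones. Let $\iota:\PP^N\to\PP^{2N+1}$ be the map $x\mapsto(x,x)$. We use two standard facts.
\begin{enumerate}
\item[(J1)] One has $\deg(X\#Y)=\deg X\deg Y$ and
$$
h(X\#Y)=\deg(Y)h(X)+\deg(X)h(Y);
$$
see \cite[Section 4.2]{BGS}.
\item[(J2)] If $p+q\geq n$ and the generic fibers meet properly, then
$$
\iota_*(X.Y)=(X\#Y)\cdot u_0\cdots u_N
$$
up to rational equivalence inside closed fibers. This is the reduction to the diagonal; see \cite[Example 8.4.5 and Section 20.2]{Fulton} and \cite[Sections 5.4 and 5.5]{BGS}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Both sides are bilinear in $X$ and $Y$. Suppose first that $X$ lies in the fiber over a prime $\pp$ with residue field $k$. Then $\deg X=0$, and $h(X)$ is $\log\#k$ times the degree of $X$ in $\PP^N_k$. The classical B\'ezout theorem over $k$ gives $h(X.Y)=\deg(Y)h(X)$, so equality holds. The same applies to $Y$. We may therefore assume that $X$ and $Y$ are non-zero effective cycles with flat components.

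Let $W=X\#Y$ and $d=\deg X\deg Y$. For each $\sigma$, fix a Chow form $R_\sigma$ of $W_\sigma$. Consider a cycle $Z$ on $\PP^{2N+1}_{\OK}$ with non-zero effective generic fiber, and a linear form $\ell$ over $\OK$ that vanishes on no component of that fiber. By \eqref{InductionEqn} and Lemma \ref{CutLem},
$$
h(Z\cdot\ell)=h(Z)+\sum_\sigma\log\frac{\|R_{Z_\sigma}(\ell^\sigma,\cdot)\|_{\varphi_0}}{\|R_{Z_\sigma}\|_{\varphi_0}}
$$
for any Chow forms $R_{Z_\sigma}$. A component of $Z$ in a closed fiber has the same height as its hyperplane section, so such components do not affect this formula.

As noted in the proof of Proposition \ref{LimitProp}, the forms $u_0,\ldots,u_N$ successively cut the generic fiber of $W$ properly. Applying the last formula $n$ times and using (C2) and (J2),
\begin{equation}\label{TelescopeEqn}
h\big(\iota_*(X.Y)\big)=h(W)+\sum_\sigma\log\frac{\|R_\sigma(u,\cdot)\|_{\varphi_0}}{\|R_\sigma\|_{\varphi_0}} .
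\end{equation}

The map $\iota$ multiplies the lengths of vectors by $\sqrt2$. So $r$ applications of \eqref{InductionEqn} give
$$
h\big(\iota_*(X.Y)\big)=h(X.Y)+[K:\Q]\,\frac{rd}2\log2 .
$$
Modulo the forms $u_j$, a $\varphi_0$-Gaussian form is $\sqrt2$ times a standard Gaussian form in $x$. By (C1), this gives $\|R_\sigma(u,\cdot)\|_{\varphi_0}=2^{rd/2}\|R_\sigma^\Delta\|$. These two contributions cancel in \eqref{TelescopeEqn}. Using (J1), we obtain
\begin{equation}\label{ExactEqn}
h(X.Y)=\deg(Y)h(X)+\deg(X)h(Y)+\sum_\sigma\log\frac{\|R^\Delta_\sigma\|}{\|R_\sigma\|_{\varphi_0}} .
\end{equation}
By Theorem \ref{MonotoneThm}, each term of the last sum is non-positive, and it vanishes exactly in the stated case.
\end{proof}

\begin{rem}
Combining \eqref{ExactEqn} with Propositions \ref{MonotoneProp} and \ref{LimitProp} gives an exact formula for the deficit:
$$
\deg(Y)h(X)+\deg(X)h(Y)-h(X.Y)=\sum_\sigma\int_0^1\!\!\int_{W_\sigma}\sum_{i>r}\frac{\rho\,c_i^2}{1-\rho^2c_i^2}\,d\gamma_{\varphi_\rho}\,d\rho .
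$$
Here $W_\sigma$ denotes the product of the affine cones over $X_\sigma$ and $Y_\sigma$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{ManyCor}]
All the affine cones contain the origin. So an excess component in a partial intersection would force one in the total intersection. Hence every partial intersection is proper. For $j<k$, the generic fiber of $X_1.\cdots.X_j$ is effective and has degree $\deg X_1\cdots\deg X_j$. The claim follows from Theorem \ref{MainThm} by induction.
\end{proof}

For improper intersections we use the expression of the height in terms of Chow forms. If $Z$ is an effective cycle over $K$ and $R$ is a Chow form of $Z$ with coefficients in $K$, then
\begin{equation}\label{ChowHeightEqn}
h(Z)=\sum_\pp\log\|R\|_\pp+\sum_\sigma\log\|R^\sigma\| .
\end{equation}
Here $\|R\|_\pp$ is the largest $\pp$-adic absolute value of a coefficient, normalized so that the product formula holds. The archimedean norms are taken for the standard metric. This is proved in \cite{PhilipponI,Soule} and \cite[Section 4.3]{BGS} with averages over spheres. The two normalizations differ by a multiple of the degree, and ours is the one that gives coordinate subspaces height zero.

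\begin{proof}[Proof of Theorem \ref{ImproperThm}]
Let $R$ be a Chow form of $W=X\#Y$ over $K$. We use the coordinates $(u,x)$, which differ from $(x,y)$ by a unimodular change. Write an $m$-tuple of linear forms as $\mathbf au+\mathbf bx$, and regard $R$ as a polynomial $R(\mathbf a,\mathbf b)$. It is homogeneous of total degree $md$. Let $R_0$ be its part of lowest degree in $\mathbf b$, and let $w$ be that degree.

The polynomial $R_0$ is a Chow form of the limit $W_0$ of $W$ under $(u,x)\mapsto(u/t,x)$ as $t\to0$; see \cite{KSZ}. The affine cone over $W_0$ is the normal cone, in the affine cone over $W$, of the subscheme $\{u=0\}$; see \cite[Section 5.1]{Fulton}. We compute the height of $W_0$ with $(u,x)$ as standard coordinates.

We first bound this height. Clearly $\|R_0\|_\pp\leq\|R\|_\pp$ for every prime. Fix $\sigma$ and omit it from the notation. Since $v=2x-u$, the forms \eqref{FormsEqn} have coefficients $(\alpha\mathbf a-\beta\mathbf b,\,2\beta\mathbf b)$. The function
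$$
\zeta\mapsto\zeta^{-w}R(\alpha\mathbf a-\zeta\beta\mathbf b,\ 2\zeta\beta\mathbf b)
$$
is a polynomial, and its value at $0$ is $\alpha^{md-w}(2\beta)^wR_0(\mathbf a,\mathbf b)$. Apply the sub-mean value inequality on the unit circle to the logarithm of its modulus, and take expectations. This gives
\begin{equation}\label{InitialEqn}
\log\|R\|_{\varphi_\rho}\geq(md-w)\log\alpha+w\log(2\beta)+\log\|R_0\| .
\end{equation}
Choose $\rho=\frac35$, so that $\alpha^2=(2\beta)^2=\frac45$ and $1-\rho^2=\alpha^4$. Since $\M(\rho)\leq\M(0)$,
$$
\log\|R_0\|\leq\log\|R\|_{\varphi_0}+\frac{(m-2r)d}{2}\log\frac54=\log\|R\|_{\varphi_0}+c'd .
$$
Summing over all places and using \eqref{ChowHeightEqn},
$$
h(W_0)\leq h(W)+c'[K:\Q]\,d .
$$

By (J1), it remains to show that $\sum_Ch(C)\leq h(W_0)$. The normal cone maps onto its base and is invariant under scaling of $u$. So for each component $C$ of $X\cap Y$ there is an irreducible component $D$ of $W_0$ with $D\cap\{u=0\}=C$ as sets. Distinct $C$ give distinct $D$. Heights of effective cycles are non-negative, so it is enough to prove that $h(C)\leq h(D)$.

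If $D\subset\{u=0\}$, then $D=C$. Otherwise some $u_j$ does not vanish identically on $D$. The hyperplane $\{u_j=0\}$ has degree one and height zero, so Theorem \ref{MainThm} gives $h(D\cdot u_j)\leq h(D)$. Some component $D'$ of $D\cap\{u_j=0\}$ contains $C$. It satisfies $D'\cap\{u=0\}=C$, and $h(D')\leq h(D)$ by non-negativity. Induction on $\dim D$ completes the proof.
\end{proof}

\appendix

\section{Linear subspaces and separated variables}
Let $E,F\subset\Z^n$ be primitive sublattices of ranks $p$ and $q$ such that $E+F$ has finite index. Let $X$ and $Y$ be the corresponding linear subspaces of $\PP^N_\Z$. Then
$$
h(X)=\log\covol E,\qquad h(Y)=\log\covol F,
$$
and
$$
h(X.Y)=\log\covol(E\cap F)+\log[\Z^n:E+F].
$$
The numbers $c_i=\cos\theta_i$ are constant, where the $\theta_i$ are the principal angles between the two subspaces. Integrating the formula for the deficit in $\rho$ gives
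$$
\covol(E\cap F)\,[\Z^n:E+F]=\covol E\,\covol F\prod_{i>r}\sin\theta_i .
$$
This is the identity underlying the inequality of \cite{Schmidt,SV}. For coordinate subspaces meeting properly the product of sines equals one. So Theorem \ref{MainThm} is sharp for all $N$, $p$ and $q$.

Equality also occurs for varieties of arbitrarily large degree. In $\PP^5_\Z$, take
$$
X=\{x_0^j+x_1^j=x_2^j\},\qquad Y=\{x_3^k+x_4^k=x_5^k\}.
$$
These depend on orthogonal sets of variables, so $h(X.Y)=k\,h(X)+j\,h(Y)$.

\section{Further Questions and Observations}
Theorem \ref{MainThm} is optimal, but we have no reason to think that Theorem \ref{ImproperThm} is.

\begin{ques}
Does Theorem \ref{ImproperThm} hold with $c'=0$?
\end{ques}

Inequality \eqref{InitialEqn} becomes an equality as $\rho\to1$. So the answer would be yes if $\log\|R\|_{\varphi_\rho}$ were a convex function of $\log(1-\rho^2)$. For two linear subspaces this convexity can be read off from the determinant in the proof of Lemma \ref{AngleLem}. We do not know whether it holds for arbitrary cones.

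Theorem \ref{VariationThm} applies to every path of Hermitian forms, and we have used only one such path.

\begin{ques}
Do other determinant inequalities, such as those of Brascamp-Lieb type, give sharp height bounds for subvarieties of products of projective spaces or of Grassmannians?
\end{ques}

\end{document}
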